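# Random codebooks are optimal to second order for vector quantization in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distortion of optimal high-resolution quantizers in $\mathbb R^d$ is governed by Zador's constant $G_d$. This constant has long been known to lie between a sphere bound and a random coding bound, which differ by a relative term of order $1/d$. The true term of that order has remained unknown.

This paper shows that the random coding bound is exact up to a relative error $O(\log^2 d/d^2)$. The usual volume argument is replaced by a local comparison of Gaussian vectors. The same comparison shows that equal balls of total density $\rho$ cover at most a fraction $1-e^{-\rho}+o(1)$ of a high-dimensional space or sphere, which is sharp. It also gives the constant term in the finite-blocklength expansion for lossy compression of a Gaussian source.

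## 1. Introduction

A quantizer replaces each point of $\mathbb R^d$ by the nearest point of a finite codebook $\mathbf c=(c_1,\dots,c_k)$. For a source distribution $P$, its quality is measured by the distortion
$$R(\mathbf c)=\int\min_{j\le k}\|x-c_j\|^2\,dP(x).$$
If $P$ has a density $f$ and a finite moment of some order larger than 2, Zador's theorem [4, 17] states that
$$\inf_{\mathbf c}R(\mathbf c)\sim d\,G_d\,\|f\|_{d/(d+2)}\,k^{-2/d}\qquad(k\to\infty).$$
The constant $G_d$ depends only on the dimension. Its classical values are $G_1=1/12$ and $G_2=5/(36\sqrt3)$.

For general $d$, with $V_d$ the volume of the unit ball, Zador [17] proved that
$$\frac{1}{(d+2)V_d^{2/d}}\ \le\ G_d\ \le\ Z_d:=\frac{\Gamma(1+2/d)}{d\,V_d^{2/d}}.\tag{1}$$
The lower bound treats the quantization cells as balls. The upper bound draws the code points at random. By Stirling's formula, (1) gives
$$\frac{\log(\pi d)-2}{d}+O(d^{-2})\le\log(2\pi e\,G_d)\le\frac{\log(\pi d)-2\gamma}{d}+O(d^{-2}),\tag{2}$$
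where $\gamma=0.577\ldots$ is Euler's constant. The question left open is whether a well-designed codebook can beat a random one at order $1/d$.

Lattices are known to reach the limit $1/(2\pi e)$ [18], and to come within a factor $1+O(1/d)$ of the sphere bound [11]. On the other side, Conway and Sloane [2] conjectured in 1985 a lower bound which agrees with $Z_d$ at order $1/d$. To our knowledge, even this asymptotic consequence of their conjecture has not been proved.

Behind this question lies a problem on partial coverings. Equal balls of total density 1, placed at random, leave a fraction $1/e$ of space uncovered. Erdős, Few and Rogers [3] showed in 1964 that in high dimension every arrangement leaves some fixed positive fraction uncovered, but their bound is far from $1/e$. Hoehner and Kur [5] obtained the sharp value for $N$ caps on a sphere, under two restrictions: the caps come in antipodal pairs, and $\log N=o(\sqrt d)$. Euclidean space corresponds to the opposite regime, where $N\to\infty$ first.

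Volume arguments are also wasteful in the statistical theory of quantization, where covering numbers introduce a spurious dependence on $d$. Levrard [8], following [1], removed this dependence in three steps: localize the problem, expand the squared distances into inner products, and compare the resulting Gaussian process with a simpler one. The present argument has a similar shape, but concerns the geometry of a fixed codebook. Under a small Gaussian perturbation of the source point, the squared distances to the code points become a Gaussian vector, up to a common term. This vector is then compared with one that has independent coordinates.

This closes the gap in (2), in favor of the upper bound. It also settles the partial covering problem, both in space and on the sphere, with neither of the two restrictions above.

Section 2 sets the notation and states the comparison inequalities. Section 3 gives the bound on $G_d$, the covering theorems, and an application to the Gaussian source. All proofs are in Section 4.

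## 2. Notation and definitions

Throughout, $g$ is a standard Gaussian vector in $\mathbb R^d$. The standard normal density and distribution function are $\varphi$ and $\Phi$, and $\bar\Phi=1-\Phi$. Logarithms are natural. The symbols $o$ and $O$ refer to $d\to\infty$, and are uniform over codebooks.

**Definition 2.1.** A *periodic codebook* $\Lambda$ is a finite union of translates of a full-rank lattice $\mathcal L\subset\mathbb R^d$. Let $\lambda$ be its number of points per unit volume, let $X$ be uniform on $\mathbb R^d/\mathcal L$, and let $D=\operatorname{dist}(X,\Lambda)$. The normalized second moment of $\Lambda$ is
$$G(\Lambda)=\lambda^{2/d}\,\mathbb ED^2/d.$$
The codebook is *normalized* if $\lambda V_d=1$.

Since $G(\Lambda)$ is invariant under scaling, only normalized codebooks need be considered. For these, $G(\Lambda)=\mathbb ED^2/(dV_d^{2/d})$, and
$$\mathbb E\,\#\{c\in\Lambda:\|c-X\|\le r\}=r^d.\tag{3}$$
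Thus the balls of radius $r$ centered on $\Lambda$ have total density $\rho=r^d$, and they leave a fraction $\mathbb P(D>r)$ of space uncovered.

**Example 1.** By (3), $\mathbb P(D>r)\ge1-r^d$. Integrating gives $\mathbb ED^2\ge d/(d+2)$, which is the lower bound in (1).

**Example 2.** Draw $k$ independent uniform points in a cubic torus of volume $kV_d$. For large $k$, the mean uncovered fraction is $(1-r^d/k)^k$, which is at most $e^{-r^d}$ and tends to it. Integrating this limit gives the factor $\Gamma(1+2/d)$ in (1).

Slepian's lemma bounds a Gaussian orthant probability below by a product when the correlations are nonnegative. Šidák's inequality [15] allows any correlations, but only for symmetric constraints. Neither hypothesis holds here, so a one-sided version is needed.

The function $b\mapsto b+\varphi(b)/\Phi(b)$ is an increasing bijection from $\mathbb R$ onto $(0,\infty)$. Indeed, its derivative is the variance of a standard normal variable conditioned to be at most $b$, and it tends to 0 at $-\infty$. Denote its inverse by $a\mapsto b(a)$, and set
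$$\psi(a)=\bar\Phi(a)+4e^{-a^2}.$$

**Proposition 2.1.** *Let $(u_j)$ be a finite or countable family of unit vectors, and let $a_j>0$. Then*
$$\mathbb P\big(\langle g,u_j\rangle\le a_j\text{ for all }j\big)\ge\prod_j\Phi\big(b(a_j)\big).\tag{4}$$
*If all $a_j\ge1$, the right-hand side is at least $\exp\big(-\sum_j\psi(a_j)\big)$.*

The ideas behind (4) are not new. Replacing symmetry by a condition on barycenters is due to Szarek and Werner [16], and was extended by Nakamura and Tsuji [10]. Meeting that condition by an exponential tilt is the device used by Mulgund [9] for the weak simplex conjecture. A short direct proof is given in Section 4.1, and none of these results is assumed.

The next proposition transfers (4) from half-spaces to balls.

**Proposition 2.2.** *Let $\Lambda$ be normalized. Let $Y$ be uniform on $\mathbb R^d/\mathcal L$ and independent of $g$. For $\sigma>0$, put $X=Y+\sigma g$, which is again uniform, and $D=\operatorname{dist}(X,\Lambda)$. Then, for every $s>0$, with $\kappa=d\sigma/\sqrt s$,*
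$$\mathbb P\big(D^2-\sigma^2\|g\|^2\ge s\big)\ge\exp\Big(-s^{d/2}e^{\kappa^2/2}\big[1+8(1+\kappa)e^{-\kappa^2/4}\big]\Big)-s^{d/2}e^{\kappa}.$$

The parameter $\kappa$ sets the scale of the localization. When $\kappa$ is large, each code point is unlikely to be the nearest one, and the comparison loses little. When $\kappa^4\ll d$, the fluctuations of $\|g\|^2$ are harmless. Both requirements can be met in high dimension.

## 3. Results

### 3.1. Distortion bound

The main theorem is as follows.

**Theorem 3.1.** *There is a sequence $\epsilon_d=(8+o(1))\log^2d/d^2$ such that every periodic codebook in $\mathbb R^d$ satisfies $G(\Lambda)\ge(1-\epsilon_d)Z_d$. Moreover,*
$$(1-\epsilon_d)Z_d\le G_d\le Z_d.$$
*In particular,*
$$\log(2\pi e\,G_d)=\frac{\log(\pi d)-2\gamma}{d}+O\Big(\frac{\log^2d}{d^2}\Big).$$

In coding terms, the two bounds in (1) differ by $1-\gamma+o(1)$ nats, about 0.61 bit, per block of length $d$. Theorem 3.1 shows that no design, lattice or not, recovers more than $O(\log^2d/d)$ nats of this difference.

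The bound conjectured in [2] can be written
$$G_d\ \ge\ C_d:=\frac{2(d+3-2H_{d+2})}{d(d+1)}\Big(\frac{\Delta_d}{V_d}\Big)^{2/d},$$
where $H_m$ is the harmonic number and $\Delta_d$ is Rogers' simplex bound on packing density. Daniels' estimate $\Delta_d=(d/e)2^{-d/2}(1+O(1/d))$, for which see [13], gives
$$C_d=\big(1-(2+o(1))\log^2d/d^2\big)Z_d.$$
Theorem 3.1 therefore establishes the conjectured bound up to a factor $1-O(\log^2d/d^2)$, and its error has the same order as the gap between $C_d$ and $Z_d$. It does not prove the exact inequality $G_d\ge C_d$, since it has 8 in place of 2.

### 3.2. Partial coverings

The comparison controls the whole distribution of the quantization error.

**Theorem 3.2.** *There is an absolute constant $C$ such that, for all $d\ge2$ and $\rho>0$, every periodic arrangement of equal balls of total density $\rho$ in $\mathbb R^d$ leaves uncovered a fraction at least*
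$$e^{-\rho}-C\,\frac{\log^{3/2}d}{\sqrt d}.$$

By Example 2, the term $e^{-\rho}$ cannot be increased. The problem studied in [3] thus has the limiting answer $1-e^{-\rho}$ for the largest covered fraction. Some restriction on the radii is necessary, since smaller and smaller balls can fill the gaps.

For a lattice, the case $\rho=1$ says that at least a fraction $1/e-o(1)$ of the Voronoi cell lies outside the concentric ball of equal volume. In this sense the cells of good lattice quantizers do not become spherical.

The same statement holds on the sphere $S^d\subset\mathbb R^{d+1}$, with its uniform probability measure.

**Theorem 3.3.** *Let $N=N(d)$ and $p=p(d)$ satisfy $N\to\infty$ and $Np\to\rho\in(0,\infty)$. Then the largest measure of a union of $N$ caps of measure $p$ in $S^d$ tends to $1-e^{-\rho}$.*

Unlike the result of [5], this requires no symmetry and no upper bound on $N$. In particular it applies to codebooks of exponential size, which is the case needed next.

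### 3.3. Gaussian source example

Fix $\delta,\varepsilon\in(0,1)$, and let $Z$ be a standard Gaussian vector in $\mathbb R^d$. Let $k_d^*$ be the smallest size of a codebook such that
$$\mathbb P\Big(\min_j\|Z-c_j\|^2>d\delta\Big)\le\varepsilon.$$
Write $z=\Phi^{-1}(1-\varepsilon)$. Kostina and Verdú [6] determined $\log k^*_d$ within a window of width $\frac12\log d+\log\log d+O(1)$. Theorem 3.3 determines it within $o(1)$.

**Proposition 3.1.** *As $d\to\infty$,*
$$\log k_d^*=\frac d2\log\frac1\delta+z\sqrt{\frac d2}+\frac12\log d+\frac12\log\big(2\pi\delta(1-\delta)\big)-\frac{z^2+2}{6}-\gamma+o(1).$$

If Theorem 3.3 is replaced by a union bound, the proof gives a lower bound with $-1$ in place of $-\gamma$. This is the same gap of $1-\gamma$ nats as in Section 3.1.

## 4. Proofs

### 4.1. Proof of Proposition 2.1

The argument adds one constraint at a time, using the following one-dimensional lemma.

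**Lemma 4.1.** *Let $a>0$. Let $\xi$ have density $\varphi h$, where $h$ is log-concave. If $\mathbb P(\xi\le a)>0$ and $\mathbb E[\xi\mathbf 1_{\xi\le a}]=0$, then $\mathbb P(\xi\le a)\ge\Phi(b(a))$.*

*Proof.* Put $b=b(a)$, $m=a-b=\varphi(b)/\Phi(b)$ and $q(t)=\varphi(t-m)$. Then
$$\int_{-\infty}^aq=\Phi(b),\qquad\int_{-\infty}^atq(t)\,dt=m\Phi(b)-\varphi(b)=0.$$
The density of $\xi$ is proportional to $qH$, with $H$ log-concave. Scale $H$ so that $\int_{-\infty}^aqH=\Phi(b)$. By the assumption on $\xi$,
$$\int_{-\infty}^a(H-1)\,\ell\,q=0\quad\text{for every affine function }\ell.\tag{5}$$

We claim that $H\le1$ on $(a,\infty)$. Otherwise the interval $\{H>1\}$ contains a point larger than $a$. Let $t_0$ be its infimum.

- If $t_0=-\infty$, then $H>1$ on $(-\infty,a]$, contradicting (5) with $\ell=1$.
- If $-\infty<t_0<a$, then $(H(t)-1)(t-t_0)$ is nonnegative on $(-\infty,a]$ and positive on $(t_0,a)$, again contradicting (5).
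- If $t_0\ge a$, then $H\le1$ on $(-\infty,a)$, so (5) forces $H=1$ almost everywhere there. Log-concavity then gives $H\le1$ on $(a,\infty)$, a contradiction.

The claim yields $\mathbb P(\xi>a)/\mathbb P(\xi\le a)\le\bar\Phi(b)/\Phi(b)$, which proves the lemma. ∎

By monotone convergence it suffices to prove (4) for a finite family, of size $N$. Let $K_0=\mathbb R^d$ and $K_j=K_{j-1}\cap\{x:\langle x,u_j\rangle\le a_j\}$. Define
$$L_j(w)=\mathbb E\big[e^{\langle w,g\rangle}\mathbf 1_{K_j}(g)\big],\qquad F_j=\min_{w\in\mathbb R^d}L_j(w).$$
Each $K_j$ contains a ball around the origin. Hence the smooth function $L_j$ tends to infinity with $\|w\|$, and the minimum is attained. Also $F_0=1$.

Fix $j\ge1$ and let $w$ minimize $L_j$. Let $\mu$ be the probability measure with density $e^{\langle w,x\rangle}\mathbf 1_{K_{j-1}}(x)/L_{j-1}(w)$ with respect to the law of $g$. Marginals of log-concave functions are log-concave [12], so under $\mu$ the variable $\xi=\langle x,u_j\rangle$ has density $\varphi h$ with $h$ log-concave. Moreover,
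$$\mathbb E_\mu[\xi\mathbf 1_{\xi\le a_j}]=\frac{\langle\nabla L_j(w),u_j\rangle}{L_{j-1}(w)}=0.$$
Lemma 4.1 gives
$$F_j=L_{j-1}(w)\,\mu(\xi\le a_j)\ge F_{j-1}\,\Phi(b(a_j)).$$
Since $\mathbb P(g\in K_N)=L_N(0)\ge F_N$, inequality (4) follows.

Now let $a\ge1$, $b=b(a)$ and $m=a-b$. As $\varphi(0)/\Phi(0)<1$, we have $b>0$, and so $m\le2\varphi(b)$. Therefore
$$\frac{\varphi(b)^2}{\varphi(a)^2}=e^{2mb+m^2}\le e^{4\varphi(1)+2/\pi}\le5.$$
Next, $\bar\Phi(b)\le\bar\Phi(a)+m\varphi(b)\le\bar\Phi(a)+2\varphi(b)^2$. The bound $\bar\Phi(b)\le\frac12e^{-b^2/2}$ gives $\bar\Phi(b)^2\le2\varphi(b)^2$. Using $-\log(1-x)\le x+x^2$ on $[0,1/2]$, we obtain
$$-\log\Phi(b)\le\bar\Phi(a)+4\varphi(b)^2\le\bar\Phi(a)+20\varphi(a)^2\le\psi(a).$$
This proves the second assertion.

### 4.2. Proof of Proposition 2.2

Expanding the squares gives
$$D^2-\sigma^2\|g\|^2=\min_{c\in\Lambda}\big(\|c-Y\|^2-2\sigma\langle g,c-Y\rangle\big).$$
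Almost surely $Y\notin\Lambda$. The event $E=\{D^2-\sigma^2\|g\|^2\ge s\}$ then occurs exactly when $\langle g,u_c\rangle\le a_c$ for every $c\in\Lambda$, where
$$u_c=\frac{c-Y}{\|c-Y\|},\qquad a_c=\frac{\|c-Y\|^2-s}{2\sigma\|c-Y\|}.$$

For $a\ge0$, the inequality $a_c\le a$ is equivalent to
$$\|c-Y\|\le\sigma a+\sqrt{s+\sigma^2a^2}=\sqrt s\,\exp\big(\operatorname{arsinh}(\sigma a/\sqrt s)\big).$$
Since $\operatorname{arsinh}x\le x$ for $x\ge0$, formula (3) gives
$$\mathbb E\,\#\{c:a_c\le a\}\le s^{d/2}e^{\kappa a}\qquad(a\ge0).\tag{6}$$

Let $B$ be the event that some $a_c$ is less than 1, and let $S=\sum_{c:\,a_c\ge1}\psi(a_c)$. Both depend only on $Y$. Proposition 2.1, applied conditionally on $Y$, shows that $\mathbb P(E\mid Y)\ge e^{-S}-\mathbf 1_B$. By Jensen's inequality and (6),
$$\mathbb P(E)\ge e^{-\mathbb ES}-s^{d/2}e^\kappa.$$
Finally, write $\psi(a_c)=\int_{a_c}^\infty(\varphi(a)+8ae^{-a^2})\,da$ and use (6) again:
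$$\mathbb ES\le s^{d/2}\int_1^\infty\big(\varphi(a)+8ae^{-a^2}\big)e^{\kappa a}\,da\le s^{d/2}\Big(e^{\kappa^2/2}+8(1+\kappa)e^{\kappa^2/4}\Big).$$
The proposition follows.

### 4.3. Proof of Theorems 3.1 and 3.2

Let $\Lambda$ be normalized. In Proposition 2.2, take
$$L=\log d,\qquad\sigma^2=4L/d^2,$$
and put
$$T=D^2-\sigma^2(\|g\|^2-d),\qquad t_0=d^{-12/d},\qquad t_1=(3L)^{2/d}.$$
Note that $\mathbb ET=\mathbb ED^2$.

**Lemma 4.2.** *There is a sequence $\eta=(4+o(1))L^2/d$ such that, for $d$ large and all $t\in[t_0,t_1]$,*
$$\mathbb P(T\ge t)\ge\exp\big(-(1+\eta)t^{d/2}\big)-d^{-3/2}\,t^{d/2}.$$

*Proof.* Apply Proposition 2.2 with $s=t-4L/d$. Uniformly in $t$, we have $s=1+O(L/d)$ and $\kappa^2=4L/s=4L+O(L^2/d)$. Since $t=s(1+\kappa^2/d)$ and $\log(1+x)\ge x-x^2/2$ for $x\ge0$,
$$s^{d/2}e^{\kappa^2/2}\le t^{d/2}e^{\kappa^4/(4d)}.$$
Here $\kappa^4/(4d)=(4+o(1))L^2/d$, while $8(1+\kappa)e^{-\kappa^2/4}=O(\sqrt L/d)$. This gives the first term. For the second,
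$$s^{d/2}e^\kappa\le t^{d/2}\exp\big(\kappa^4/(4d)+\kappa-\kappa^2/2\big)=t^{d/2}d^{-2+o(1)}.\qquad∎$$

*Proof of Theorem 3.1.* Since $t_0^{d/2}=d^{-6}$, Lemma 4.2 gives $\mathbb P(T<t_0)\le3d^{-6}$. Also $t_0-T\le1+\sigma^2\|g\|^2$, and the right-hand side has $L^2$ norm at most 2 for large $d$. By the Cauchy–Schwarz inequality, $\mathbb E(t_0-T)_+\le4d^{-3}$. Hence
$$\mathbb ED^2=\mathbb ET\ge t_0+\int_{t_0}^{t_1}\mathbb P(T\ge t)\,dt-4d^{-3}.$$
We have $\int_0^{t_1}t^{d/2}dt=O(L/d)$ and $\int_{t_1}^\infty e^{-t^{d/2}}dt\le d^{-3}$. Lemma 4.2 therefore yields
$$\mathbb ED^2\ge\int_0^\infty e^{-(1+\eta)t^{d/2}}dt-o(d^{-2})=\Gamma(1+2/d)(1+\eta)^{-2/d}-o(d^{-2}).$$
As $(1+\eta)^{-2/d}\ge1-2\eta/d$, this proves $G(\Lambda)\ge(1-\epsilon_d)Z_d$.

Now let $P$ be uniform on $[0,1]^d$ and let $\mathbf c$ have $k$ points. The periodic codebook $\Lambda=\{c_1,\dots,c_k\}+\mathbb Z^d$ contains $\mathbf c$ and has $\lambda\le k$. Thus $k^{2/d}R(\mathbf c)/d\ge G(\Lambda)$. Taking the infimum over $\mathbf c$ and letting $k\to\infty$ gives $G_d\ge(1-\epsilon_d)Z_d$. The remaining assertions follow from (1) and (2). ∎

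*Proof of Theorem 3.2.* By adjusting $C$, we may assume that $d$ is large. Let the balls have radius $r$, so that $\rho=r^d$. If $\rho\le1/d$, Example 1 suffices. If $\rho\ge L$, then $e^{-\rho}\le1/d$ and there is nothing to prove.

In the remaining case, put $t=r^2+2\sigma^2\sqrt{dL}$. Then
$$t^{d/2}\le\rho\exp\big(d\sigma^2\sqrt{dL}/r^2\big)=\rho\big(1+O(L^{3/2}d^{-1/2})\big),$$
so $t\in[t_0,t_1]$. If $T\ge t$ and $\|g\|^2>d-2\sqrt{dL}$, then $D>r$. The second condition fails with probability at most $1/d$, by the inequality $\mathbb P(\|g\|^2\le d-2\sqrt{dx})\le e^{-x}$ of [7]. Lemma 4.2 now gives
$$\mathbb P(D>r)\ge e^{-\rho(1+x)}-O(1/d),\qquad0\le x=O(L^{3/2}d^{-1/2}).$$
The result follows, since $e^{-\rho}-e^{-\rho(1+x)}\le\rho e^{-\rho}x\le x$. ∎

### 4.4. Proof of Theorem 3.3

Independent uniform centers leave a mean uncovered measure $(1-p)^N\to e^{-\rho}$. It remains to show that no arrangement does better.

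Let $\Theta$ be uniform on $S^{d-1}$, and let $\bar F(\tau)$ be the probability that its first coordinate is at least $\tau$. Recall that $\bar F(a/\sqrt d)\to\bar\Phi(a)$ for fixed $a$. Fix $a_0\ge2$, and put
$$\eta_0=\sup_{a\ge a_0/2}4e^{-a^2}/\bar\Phi(a),$$
which tends to 0 as $a_0\to\infty$. Call a threshold $\tau$ *regular* if $a_0\le\sqrt d\,\tau\le d^{1/8}$.

The first step treats regular caps. It follows the passage from the sphere to Gaussian space used in [5], with Proposition 2.1 in place of Šidák's inequality.

**Lemma 4.3.** *Uniformly over finite families of unit vectors $v_j$ and regular thresholds $\tau_j$,*
$$\mathbb P\big(\langle\Theta,v_j\rangle<\tau_j\text{ for all }j\big)\ge\exp\Big(-(1+\eta_0+o(1))\sum_j\bar F(\tau_j)\Big)-o(1).$$

*Proof.* Write $\Theta=g/\|g\|$ and $\ell_\pm=\sqrt d\,(1\pm d^{-1/3})$. By Gaussian concentration, $\|g\|\in[\ell_-,\ell_+]$ outside an event of probability $2e^{-cd^{1/3}}$, with $c>0$ absolute.

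If $\|g\|\ge\ell_-$ and $\langle g,v_j\rangle<\ell_-\tau_j$, then $\langle\Theta,v_j\rangle<\tau_j$. For large $d$ we have $\ell_-\tau_j\ge a_0/2$, so $\psi(\ell_-\tau_j)\le(1+\eta_0)\bar\Phi(\ell_-\tau_j)$. By Proposition 2.1, it is enough to show that $\bar\Phi(\ell_-\tau)\le(1+o(1))\bar F(\tau)$ for regular $\tau$.

The bound $\varphi(a)/\bar\Phi(a)\le a+1$, valid for $a\ge0$, gives
$$\log\frac{\bar\Phi(\ell_-\tau)}{\bar\Phi(\ell_+\tau)}=O(d^{1/4-1/3})=o(1).$$
Moreover, $\bar\Phi(\ell_+\tau)\le\bar F(\tau)+\mathbb P(\|g\|>\ell_+)$. The last term is negligible compared with $\bar\Phi(\ell_+\tau)$, which is at least $e^{-d^{1/4}}$ for large $d$. ∎

The second step localizes the problem, so that almost all the relevant caps become regular. Let the caps be $C_j=\{x\in S^d:\langle x,u_j\rangle\ge\cos\beta\}$. Since $p\to0$, we have $\sqrt d\cos\beta\to\infty$. Define $\alpha\in(0,\pi/2]$ by
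$$\sin\alpha=\min(1,\ d^{-2/5}\tan\beta).$$
Let $Y$ be uniform on $S^d$, and let $\Theta$ be uniform on the unit sphere of $Y^\perp$. Then $X=Y\cos\alpha+\Theta\sin\alpha$ is uniform on $S^d$.

Let $v_j$ be the normalized projection of $u_j$ on $Y^\perp$. Given $Y$, the event $X\in C_j$ has the form $\langle\Theta,v_j\rangle\ge\tau_j$, for a real number $\tau_j=\tau_j(Y)$. The sum of $\bar F(\tau_j)$ over the regular $\tau_j$ has expectation at most $Np$. Apply Lemma 4.3 to these indices, then Jensen's inequality, and use a union bound for the other indices. This gives
$$\mathbb P\Big(X\notin\bigcup_jC_j\Big)\ge e^{-(1+\eta_0+o(1))Np}-o(1)-Np\;\mathbb P(\tau_1\text{ is not regular}\mid X\in C_1).\tag{7}$$
We show that the last conditional probability tends to 0.

By symmetry of the pair $(X,Y)$, we may write
$$Y=X\cos\alpha+\Theta'\sin\alpha,\qquad\Theta=X\sin\alpha-\Theta'\cos\alpha,$$
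where, given $X$, the vector $\Theta'$ is uniform on the unit sphere of $X^\perp$. Write $u_1=X\cos\theta+e\sin\theta$, with $e$ a unit vector in $X^\perp$, and put $\zeta=\langle\Theta',e\rangle$. Then $\zeta$ is independent of $X$, and $\sqrt d\,\zeta$ is bounded in probability.

The component of $u_1$ along $\Theta$ is $\sin\alpha\cos\theta-\zeta\cos\alpha\sin\theta$. Its component orthogonal to both $Y$ and $\Theta$ has norm $\sin\theta\sqrt{1-\zeta^2}$. Hence $W=\langle\Theta,v_1\rangle$ satisfies
$$\frac{W}{\sqrt{1-W^2}}=\frac{\sin\alpha\cot\theta-\zeta\cos\alpha}{\sqrt{1-\zeta^2}}.\tag{8}$$

The variable $\cot\theta$ has density proportional to $(1+y^2)^{-(d+1)/2}$, and $X\in C_1$ means $\cot\theta\ge\cot\beta$. The substitution $y\mapsto2y$ gives
$$\mathbb P(\cot\theta>2\cot\beta\mid X\in C_1)\le2(1+3\cos^2\beta)^{-(d+1)/2}\to0.$$
Also, $\sqrt d\sin\alpha\cot\beta=\min(\sqrt d\cot\beta,\ d^{1/10})\to\infty$. By (8), conditionally on $X\in C_1$,
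$$\sqrt d\,W\to\infty\text{ in probability},\qquad\mathbb P\big(\sqrt d\,W>d^{1/8}\mid X\in C_1\big)\to0.\tag{9}$$

Since $W\ge\tau_1$ when $X\in C_1$, the second statement of (9) rules out $\sqrt d\,\tau_1>d^{1/8}$. On the event $\{\sqrt d\,\tau_1<a_0\}$, and for large $d$,
$$\mathbb P\big(\sqrt d\,W\le a_0+1\mid Y,\ X\in C_1\big)\ge1-\frac{\bar F((a_0+1)/\sqrt d)}{\bar F(a_0/\sqrt d)}\ge\frac12,$$
because $\bar\Phi(a_0+1)/\bar\Phi(a_0)\le\bar\Phi(1)/\bar\Phi(0)<1/2$. Therefore
$$\mathbb P\big(\sqrt d\,\tau_1<a_0\mid X\in C_1\big)\le2\,\mathbb P\big(\sqrt d\,W\le a_0+1\mid X\in C_1\big),$$
which tends to 0 by the first statement of (9). Letting $d\to\infty$ in (7), and then $a_0\to\infty$, proves the theorem.

### 4.5. Proof of Proposition 3.1

Let $U=\frac d2\log(\|Z\|^2/d)$, and define $u_d$ by $\mathbb P(U>u_d)=\varepsilon$. The Cornish–Fisher expansion $d+z\sqrt{2d}+\frac23(z^2-1)+o(1)$ of the corresponding chi-square quantile gives
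$$u_d=z\sqrt{d/2}-(z^2+2)/6+o(1).$$
We must therefore show that $\log k_d^*=\ell_d-\gamma+o(1)$, where
$$\ell_d=\frac d2\log\frac1\delta+u_d+\frac12\log\big(2\pi d\,\delta(1-\delta)\big).$$

With $m=d/2$, the density of $U$ is $m^{m-1}\exp(u-me^{u/m})/\Gamma(m)$. By Stirling's formula, the density $f_d$ of $U-u_d$ satisfies
$$\sup_v\sqrt d\,f_d(v)=O(1),\qquad\sqrt d\,f_d(v)\to f_0:=\sqrt2\,\varphi(z)\quad\text{for fixed }v.$$
Gaussian concentration gives $\mathbb P(|U-u_d|>d^{2/3})=o(d^{-1/2})$.

Fix $y\in\mathbb R$ and let $k=\lceil e^{\ell_d+y}\rceil$. Let $r(v)$ be the value of $\|Z\|$ when $U-u_d=v$. For a $k$-point codebook, let $q(v)$ be the fraction of the sphere of radius $r(v)$ lying at squared distance more than $d\delta$ from it. The excess distortion probability $P_e$ satisfies
$$\sqrt d\,(P_e-\varepsilon)=\int_{|v|\le d^{2/3}}\big(q(v)-\mathbf 1_{v>0}\big)\sqrt d\,f_d(v)\,dv+o(1).\tag{10}$$

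A ball of radius $\sqrt{d\delta}$ meets this sphere inside a cap of angular radius $\beta(v)$, where $\sin\beta(v)=\sqrt{d\delta}/r(v)$. When $\cos\beta$ is bounded away from 0, a cap of angular radius $\beta$ in $S^{d-1}$ has measure
$$(1+o(1))\frac{\sin^{d-1}\beta}{\sqrt{2\pi d}\,\cos\beta};\tag{11}$$
see [14]. So the measure $p(v)$ of the cap of radius $\beta(v)$ satisfies $kp(v)=e^{y-v+o(1)}$, uniformly for $|v|\le d^{2/3}$. In particular,
$$1-q(v)\le2e^{y-v}\tag{12}$$
on this range, for large $d$. We also use the formula for the mean of the Gumbel law:
$$\int_{\mathbb R}\big(\exp(-e^{y-v})-\mathbf 1_{v>0}\big)\,dv=-(y+\gamma).$$

*Lower bound.* For any sequence of $k$-point codebooks and fixed $v$, Theorem 3.3 gives $\liminf q(v)\ge\exp(-e^{y-v})$. By (12), Fatou's lemma applies to (10), and
$$\liminf\sqrt d\,(P_e-\varepsilon)\ge-f_0(y+\gamma).$$
If $y<-\gamma$, then for large $d$ no $k$-point codebook has $P_e\le\varepsilon$. Hence $\log k_d^*\ge\ell_d-\gamma-o(1)$.

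*Upper bound.* Put $w(v)=r(v)\cos\beta(v)$, and draw the $k$ code points independently and uniformly on the sphere of radius $w(0)$. On the sphere of radius $r(v)$, each covers a cap whose angular radius has cosine
$$\cos\beta(v)\,\frac{w(v)^2+w(0)^2}{2w(v)w(0)}=\cos\beta(v)\big(1+O(v^2/d^2)\big).$$
By (11), this cap has measure $p'(v)=p(v)\,e^{O(v^2/d)+o(1)}$.

Thus $\mathbb Eq(v)=(1-p'(v))^k\to\exp(-e^{y-v})$ for fixed $v$. For $-d^{2/3}\le v<0$ and large $d$, we also have $\mathbb Eq(v)\le\exp(-\frac12e^{y+|v|/2})$. Together with (12), this allows dominated convergence in (10), so that
$$\sqrt d\,(\mathbb EP_e-\varepsilon)\to-f_0(y+\gamma).$$
If $y>-\gamma$, then for large $d$ some $k$-point codebook has $P_e\le\varepsilon$. Hence $\log k_d^*\le\ell_d-\gamma+o(1)$, which completes the proof.
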